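# A canonical Conca–Varbaro isomorphism and the Gröbner smoothing conjecture in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conca and Varbaro proved that if $\operatorname{in}(I)$ is square-free, then the local cohomology modules of $S/I$ and $S/\operatorname{in}(I)$ have the same Hilbert functions. We construct a canonical isomorphism between them. It exists over every Noetherian base ring and respects Frobenius and cup products. For an integral projective variety $X$ with such a degeneration, we show that all of $H^{>0}(X,\mathcal O_X)$ vanishes on an explicit birational model. This proves the conjecture of Constantinescu, De Negri and Varbaro over every field: a smooth projective variety with a square-free initial ideal is arithmetically Cohen–Macaulay with negative $a$-invariant. The characteristic zero case was recently proved by Ramkumar. We also show that square-free Gröbner degenerations preserve the number of $\mathbb F_q$-points modulo $q$.

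## 1. Introduction

Let $A$ be a nonzero Noetherian ring, let $S=A[x_1,\dots,x_n]$ be standard graded, and let $\mathfrak m=(x_1,\dots,x_n)$. Fix a term order. Let $I\subseteq\mathfrak m$ be a homogeneous ideal with a Gröbner basis of monic polynomials, which is automatic when $A$ is a field. Put

$$J=\operatorname{in}(I),\qquad R=S/I,\qquad X=\operatorname{Proj}R,\qquad X_0=\operatorname{Proj}S/J .$$

For $F\subseteq[n]$ write $x_F=\prod_{i\in F}x_i$. Let $\Delta$ be the simplicial complex of all $F$ such that no power of $x_F$ lies in $J$. Its Stanley–Reisner ring $A[\Delta]$ equals $S/J$ exactly when $J$ is square-free. When $A=K$ is a field, write $h^{ij}(M)=\dim_KH^i_{\mathfrak m}(M)_j$.

### Previous results

The main theorem of Conca and Varbaro [CV] is the following.

> If $A$ is a field and $J$ is square-free, then $h^{ij}(S/I)=h^{ij}(S/J)$ for all $i,j$.

Their proof also applies when $S/J$ is cohomologically full. Building on work of Kollár–Kovács and Dao–De Stefani–Ma, it shows that certain Ext modules are free over the base of the degeneration. This freeness method was developed further by Yu [Y], Cid-Ruiz [C], and Cid-Ruiz–Smirnov [CS]. Freeness fails over $\mathbb Z$, already for the Stanley–Reisner ring of a triangulated $\mathbb{RP}^2$. In characteristic $p$, Koley and Varbaro [KV] proved that $R$ is $F$-injective when $J$ is square-free.

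Question 4.2 of the arXiv version of [CV] became the following conjecture [CDV, Conjectures 1–3].

> **Gröbner smoothing conjecture.** Let $A=K$ be a field. If $I$ is prime, $X$ is nonsingular and $J$ is square-free, then $K[\Delta]$ is Cohen–Macaulay with negative $a$-invariant.

It was proved for degree reverse lexicographic orders in [CDV], and for smooth curves by Huang, Tarasova, Varbaro and Witt [HTVW].

The strongest results I know of are due to Ramkumar [R]. Over $\mathbb C$, he proved that square-free Gröbner degenerations canonically preserve $W_0H^i(-,\mathbb Q)$ and $\operatorname{Gr}^0_FH^i(-,\mathbb C)=H^i(-,\mathcal O)$. He deduced the conjecture in characteristic zero, even for $X$ with rational singularities. His proof uses mixed Hodge theory and leaves positive characteristic open.

### New results

**Theorem A.** *There are degree-preserving $A$-linear maps*
$$\Phi^i:H^i_{\mathfrak m}(A[\Delta])\longrightarrow H^i_{\mathfrak m}(R),$$
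*depending only on $I$ and $J$, with the following properties.*

1. *They commute with change of the base ring, and with inclusions $I\subseteq I'$ of ideals as above for the same term order. If $A$ has prime characteristic, they commute with Frobenius.*

2. *If $J$ is square-free, every $\Phi^i$ is an isomorphism. Thus*
$$H^i_{\mathfrak m}(S/I)_j\;\cong\bigoplus_{\substack{a\in\mathbb Z_{\le0}^n,\ \sum a_l=j\\ \operatorname{supp}a\in\Delta}}\widetilde H^{\,i-|\operatorname{supp}a|-1}\big(\operatorname{lk}_\Delta(\operatorname{supp}a);A\big).\tag{1}$$
*The construction also gives an isomorphism of bigraded algebras*
$$\bigoplus_{j\le0}H^*(X_0,\mathcal O(j))\cong\bigoplus_{j\le0}H^*(X,\mathcal O(j)).$$
*In particular, $H^*(\Delta;A)\cong H^*(X,\mathcal O_X)$ as graded algebras.*

3. *If $A$ is a field and $J$ is arbitrary, then*
$$\dim\operatorname{coker}\Phi^i_j+\dim\ker\Phi^{i+1}_j\le h^{ij}(S/J)-h^{ij}(S/\sqrt J).$$

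Each of parts 2 and 3 implies the Conca–Varbaro theorem, which is not used in the proof. Part 2 includes mixed characteristic, where it also determines the torsion. One cannot ask for $S$-linearity, because the two modules usually have different annihilators.

**Corollary B.** *Let $A=K$ be a field of characteristic $p>0$, and let $J$ be square-free. For all $r$ there are Frobenius-equivariant isomorphisms*
$$H^i(X,W_r\mathcal O_X)\cong H^i(\Delta;W_r(K)),$$
*where $W_r$ denotes Witt vectors of length $r$. If $K=\mathbb F_q$, then*
$$\#X(\mathbb F_q)\equiv\#X_0(\mathbb F_q)\equiv\chi(\Delta)\pmod q .$$

Knutson [Kn] suggested that the $\mathbb F_p$-point counts of the two fibres of a Gröbner degeneration should agree modulo $p$ in good cases. Corollary B proves this for all homogeneous square-free degenerations.

For $i>0$, the degree zero part of $\Phi^{i+1}$ is a map $H^i(\Delta;A)\to H^i(X,\mathcal O_X)$, which we also call $\Phi$.

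*In the next three statements, $A=K$ is any field and $I\ne\mathfrak m$ is prime.*

**Theorem C.** *For arbitrary $J$, there is a projective birational morphism $f:Y\to X$, with $Y$ normal, such that*
$$H^i(\Delta;K)\xrightarrow{\Phi}H^i(X,\mathcal O_X)\xrightarrow{f^*}H^i(Y,\mathcal O_Y)$$
*is zero for all $i>0$. In particular, if $J$ is square-free, then $f^*=0$ for all $i>0$.*

Pseudo-rational singularities are recalled in §4. They include regular points, $F$-rational singularities, and rational singularities in characteristic zero.

**Theorem D.** *Let $J$ be square-free.*

1. *If $X$ is pseudo-rational, then $R$ and $K[\Delta]$ are Cohen–Macaulay with negative $a$-invariant, and $\Delta$ is acyclic over $K$. In particular, the Gröbner smoothing conjecture holds over every field.*

2. *More generally, let $r\ge2$. Suppose that $X$ satisfies $(S_r)$ and is pseudo-rational at all points of codimension less than $r$. Then $\widetilde H^i(\Delta;K)=0$ for $i<r$, and*
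$$\operatorname{depth}R\ge\min\{r+1,\dim R\}.$$

3. *In characteristic $p>0$, the ring $R$ is $F$-rational if and only if $X$ is $F$-rational.*

4. *If $X$ is normal, then $\Delta$ is simply connected. If $X$ is a pseudo-rational surface, then $\Delta$ is contractible.*

In characteristic zero, part 1 is Ramkumar's theorem. Our proof is independent of the characteristic and does not use resolution of singularities. It also extends the conjectured vanishing to an inequality for all initial ideals.

**Corollary E.** *If $X$ is pseudo-rational, then for every term order and every $i>0$,*
$$h^i(X,\mathcal O_X)+\dim H^i(\Delta;K)+\dim H^{i+1}(\Delta;K)\le h^i(X_0,\mathcal O_{X_0}).$$

Section 2 starts from the Čech proof of Hochster's formula [BH, §5.3]. We show that the combinatorial subcomplex used there lifts to a completion of the Čech complex of $R$. Section 3 uses the fact that a tropical prevariety over a trivially valued field is a cone, and so is contractible. That argument was suggested by tropical compactifications [Te] and by the contractibility theorems of Berkovich and Thuillier [Be, Th], but it uses none of those results.

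## 2. The comparison map

Let $g_1,\dots,g_s$ be the reduced Gröbner basis of $I$. It depends only on $I$ and $J$. The *standard* monomials, those outside $J$, form an $A$-basis of $R$.

Call $w\in\mathbb Z^n$ *admissible* if the leading monomial of each $g_l$ has strictly larger $w$-weight than its other monomials. Admissible weights exist, and one weight can be chosen for finitely many ideals at once [E, §15.8]. Fix an admissible $w$. Subscripts $j$ always refer to the standard degree.

### 2.1. A filtration of the Čech complex

Let
$$C=\bigoplus_{F\subseteq[n]}R_{x_F},\qquad C'=\bigoplus_{F\subseteq[n]}(S/J)_{x_F}$$
be the Čech complexes computing $H^*_{\mathfrak m}(R)$ and $H^*_{\mathfrak m}(S/J)$.

Define $C(k)=C^w(k)\subseteq C$ as follows. Its $F$-summand is the $A$-span of the Laurent monomials $x^a$ with $a_i\ge0$ for $i\notin F$ and $w\cdot a\le k$. This is an increasing, exhaustive filtration by graded subcomplexes. It is multiplicative on each $R_{x_F}$.

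**Lemma 2.1.**

(a) *The rule $x^a\mapsto x^a$ identifies $C(k)/C(k-1)$ with the weight $k$ part of $C'$.*

(b) *If $F\notin\Delta$, then $R_{x_F}\subseteq C(k)$ for every $k$.*

(c) *For each $j$, the complex $C(k)_j$ is acyclic for $k\ll0$.*

(d) *If $v$ is another admissible weight, then for each $j$ the complex $C^w(k)_j+C^v(k)_j$ is acyclic for $k\ll0$.*

*Proof.* Let $R(k)\subseteq R$ be the span of the monomials of weight at most $k$. Division by the $g_l$ rewrites a nonstandard monomial as a combination of standard monomials of strictly smaller weight. Hence the standard monomials of weight at most $k$ form a basis of $R(k)$.

Put $y_i=t^{w_i}x_i$ and
$$\mathcal R=\bigoplus_kR(k)t^k=A[t,y_1,\dots,y_n]\subseteq R[t^{\pm1}].$$
By the previous paragraph, $y_i\mapsto x_i$ identifies $\mathcal R/t\mathcal R$ with $S/J$. Localization preserves the inclusion $\mathcal R\subseteq R[t^{\pm1}]$. So the Čech complex of $\mathcal R$ on $y_1,\dots,y_n$ is
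$$\bigoplus_kC(k)t^k.\tag{2}$$
Reducing modulo $t$ gives (a).

If $F\notin\Delta$, then $(S/J)_{x_F}=0$. By (a), the filtration of $R_{x_F}$ is constant. It is also exhaustive, which gives (b).

The ring $\mathcal R$ is standard graded over the Noetherian ring $A[t]$. By Serre's finiteness theorem,
$$H^i_{(y)}(\mathcal R)_j=\bigoplus_kH^i(C(k)_j)\,t^k$$
is a finitely generated $A[t]$-module. Multiplication by $t$ raises $k$, so the summands vanish for $k\ll0$. This proves (c).

For (d), note that $R^w(k)\cap R^v(l)$ is spanned by the standard monomials satisfying both weight bounds. Therefore
$$A[t_1,t_2,\ t_1^{w_i}t_2^{v_i}x_i:i\in[n]]=\bigoplus_{k,l}\big(R^w(k)\cap R^v(l)\big)t_1^kt_2^l.$$
The Čech complex of this ring has components $C^w(k)\cap C^v(l)$. Indeed, two fractions representing the same element of $R_{x_F}$ acquire the same numerator and denominator after expanding by suitable powers of $x_F$.

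Finite generation over $A[t_1,t_2]$ now shows that $C^w(k)_j\cap C^v(k)_j$ is acyclic for $k\ll0$. Part (d) follows from (c) and the Mayer–Vietoris sequence. ∎

Define
$$\widehat C_j=\varprojlim_{k\to-\infty}C_j/C(k)_j,\qquad \widehat C=\bigoplus_j\widehat C_j=\bigoplus_FB_F,$$
where $B_F$ is the degreewise completion of $R_{x_F}$. The filtration is multiplicative, and each Cauchy sequence lies in a single step of it. So $B_F$ is a graded ring. By (b), $B_F=0$ for $F\notin\Delta$.

The transition maps of the inverse system are surjective. By (c), the map $C_j\to C_j/C(k)_j$ is a quasi-isomorphism for $k\ll0$. The Milnor exact sequence therefore shows that the natural map
$$\iota:C\to\widehat C$$
is a quasi-isomorphism.

### 2.2. The combinatorial subcomplex

Using the $\mathbb Z^n$-grading, write $C'=G\oplus E$. Here $G$ is the sum of the components of multidegree $a\in\mathbb Z^n_{\le0}$, and $E$ is the sum of the others. Explicitly,
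$$G=\bigoplus_FG_F,\qquad G_F=\begin{cases}A[x_i^{-1}:i\in F]&F\in\Delta,\\0&F\notin\Delta.\end{cases}$$
In particular, $G$ depends only on $\Delta$. If $\sigma=\operatorname{supp}a$ is a face, then $G_a$ is the augmented cochain complex of $\operatorname{lk}_\Delta\sigma$, shifted by $|\sigma|+1$. Otherwise $G_a=0$.

If $J$ is square-free, then $E$ is acyclic. To see this, suppose $a_i>0$. For every $F$ not containing $i$, the map $(S/J)_{x_F}\to(S/J)_{x_Fx_i}$ is bijective in multidegree $a$. So $C'_a$ is, up to shift, the cone of an isomorphism.

Applying this to the Stanley–Reisner ideal of $\Delta$ gives Hochster's formula
$$H^*(G)=H^*_{\mathfrak m}(A[\Delta]),$$
whether or not $J$ is square-free.

For $F\in\Delta$, map $G_F\to B_F$ by $x_i^{-1}\mapsto x_i^{-1}$. For $F\notin\Delta$, both rings are zero. We obtain homomorphisms of graded $A$-algebras
$$G_F\xrightarrow{\ \gamma\ }B_F\xleftarrow{\ \iota\ }R_{x_F}.\tag{3}$$
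They commute with the restriction maps for $F\subseteq F'$. This is clear if $F'\in\Delta$, and otherwise it holds because $B_{F'}=0$. Hence $\gamma:G\to\widehat C$ is a map of complexes. Define
$$\Phi=H(\iota)^{-1}\circ H(\gamma).$$

### 2.3. Proof of Theorem A

In degree $j$, we may compute $\Phi$ with $C_j/C(k)_j$ in place of $\widehat C_j$, for any $k\ll0$. By Lemma 2.1(d), we may also use $C_j/(C^w(k)_j+C^v(k)_j)$. The formula for $\gamma$ does not involve the weight, so $\Phi$ does not depend on $w$.

*Part 1.* The maps (3) are compatible with base change. They are compatible with $I\subseteq I'$ once we choose a weight admissible for both ideals. In prime characteristic they commute with Frobenius, because they are ring homomorphisms.

*Parts 2 and 3.* Fix $j$. The complex $G_j$ has finite rank. Choose $k$ so small that $C(k)_j$ is acyclic and all weights occurring in $G_j$ exceed $k$. Then
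$$\gamma:G_j\longrightarrow C_j/C(k)_j$$
is a map of filtered complexes whose filtrations are exhaustive and bounded below.

By Lemma 2.1(a), the associated graded map is the inclusion of $G_j$ into the part of $C'_j$ of weight greater than $k$. Hence $\gamma$ is injective. Its cokernel $Q$ has an exhaustive, bounded below filtration whose graded pieces are the components of $E_j$ of weight greater than $k$. The long exact cohomology sequence gives
$$0\to\operatorname{coker}\Phi^i_j\to H^i(Q)\to\ker\Phi^{i+1}_j\to0.$$

If $J$ is square-free, then $E$ is acyclic, and hence so is $Q$. Thus $\Phi$ is bijective, and (1) follows.

If $A$ is a field, the filtration of $Q$ gives
$$\dim H^i(Q)\le\dim H^i(E_j)=h^{ij}(S/J)-h^{ij}(S/\sqrt J),$$
which proves part 3.

It remains to treat products when $J$ is square-free. In degrees $j\le0$, the maps (3) for $F=\emptyset$ are isomorphisms: each ring is $A$ in degree zero and vanishes in negative degrees. So in these degrees the maps
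$$C'\hookleftarrow G\to\widehat C\leftarrow C$$
remain quasi-isomorphisms after deleting the summands with $F=\emptyset$.

After a shift, the outer complexes then compute the cohomology of the sheaves $\mathcal O(j)$ on $X_0$ and on $X$. All three maps come from compatible ring homomorphisms, so they preserve the Čech cup product. In degree zero, $G$ becomes the simplicial cochain algebra of $\Delta$. ∎

### 2.4. Proof of Corollary B

Apply $W_r$ to the degree zero parts of (3) for $F\ne\emptyset$, and form Čech complexes. For any ring $B$, the additive group $W_r(B)$ has a functorial finite filtration with quotients $B$. So both maps remain quasi-isomorphisms.

The outer complexes compute $H^*(\Delta;W_r(K))$ and $H^*(X,W_r\mathcal O_X)$. By functoriality, the resulting isomorphism is $W_r(K)$-linear and commutes with Frobenius and with restriction in $r$.

Let $K=\mathbb F_q$. Passing to the limit gives $H^i(X,W\mathcal O_X)\cong H^i(\Delta;W(\mathbb F_q))$, on which the $q$-power Frobenius $\mathrm{Fr}_q$ acts as the identity. For a proper $\mathbb F_q$-scheme, Berthelot, Bloch and Esnault [BBE, §1] proved that
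$$\#X(\mathbb F_q)\equiv\sum_i(-1)^i\operatorname{Tr}\big(\mathrm{Fr}_q\mid H^i(X,W\mathcal O_X)\otimes\mathbb Q\big)\pmod q .$$
In our case the right side is $\chi(\Delta)$. Finally,
$$\#X_0(\mathbb F_q)=\sum_{\emptyset\ne F\in\Delta}(q-1)^{|F|-1}\equiv\chi(\Delta)\pmod q.\qquad∎$$

## 3. Proof of Theorem C

Now $A=K$ is a field and $I\neq\mathfrak m$ is prime. Deleting the variables that lie in $I$ changes none of $X$, $\Delta$, $\Phi$. So assume that no variable lies in $I$. Then no $g_l$ is a monomial.

Let $\mathcal X=\operatorname{Proj}\mathcal R\to\mathbb A^1=\operatorname{Spec}K[t]$. Its fibre over $0$ is $X_0$, and its restriction over $\mathbb G_m$ is $X\times\mathbb G_m$.

**Step 1: two birational models.** Consider the following finite lists of nonzero rational functions $\varphi$. To each we attach an affine-linear function $\ell_\varphi$ on $\mathbb R^n$.

* (i) The functions $\varphi=x^a/x^b$, where $x^a,x^b$ are two variables or two monomials of the same $g_l$. Put $\ell_\varphi(u)=u\cdot(a-b)$.
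* (ii) The functions $\varphi=y_i/y_j=t^{w_i-w_j}x_i/x_j$. Put $\ell_\varphi(u)=(u_i+w_i)-(u_j+w_j)$.

The functions (i) define a rational map from $X$ to a product of projective lines. Let $Y$ be the normalization of the closure of its graph, and let $f:Y\to X$ be the projection.

On $Y\times\mathbb G_m$, all functions (i) and (ii) are morphisms to $\mathbb P^1$. There is also a morphism $f\times\mathrm{id}:Y\times\mathbb G_m\to\mathcal X$. Let $Z$ be the closure of the graph of all these morphisms in
$$\big((Y\times\mathbb A^1)\times_{\mathbb A^1}\mathcal X\big)\times\prod_\varphi\mathbb P^1.$$
Then:

* $Z$ is integral and projective over $\mathbb A^1$, and it equals $Y\times\mathbb G_m$ over $\mathbb G_m$;
* the projection $\pi:Z\to\mathcal X$ is projective and birational;
* every $\varphi$ is a morphism $Z\to\mathbb P^1$.

Let $Z_0$ be the fibre over $t=0$. It is covered by the open sets $V_i=Z_0\cap\pi^{-1}(D_+(y_i))$.

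**Step 2: a contractible refinement.**

**Lemma 3.1.** *There are a finite open cover $\{U_\sigma\}_{\sigma\in\Sigma}$ of $Z_0$, a contractible simplicial complex $N$ on $\Sigma$, and a simplicial map $\lambda:N\to\Delta$ such that:*

* *$U_\sigma\subseteq V_{\lambda(\sigma)}$ for every $\sigma$;*
* *if $U_{\sigma_0}\cap\dots\cap U_{\sigma_e}\neq\emptyset$, then $\{\sigma_0,\dots,\sigma_e\}\in N$.*

*Some $U_\sigma$ may be empty.*

*Proof.* Let $T\subseteq\mathbb R^n$ be the set of $u$ such that, for each $l$, the minimum of $u\cdot a$ over the monomials $x^a$ of $g_l$ is attained at least twice. The set $T$ contains $0$ and is stable under positive scaling. Put
$$\mu(u)=\{i:u_i+w_i\text{ is minimal}\}.$$
We claim that
$$\mu(u)\in\Delta\quad\text{for all }u\in T.\tag{4}$$
Otherwise, the leading monomial $x^a$ of some $g_l$ is supported in $\mu(u)$. Let $x^b$ be any other monomial of $g_l$. The two monomials have the same degree, so $(u+w)\cdot a\le(u+w)\cdot b$. Since $w\cdot a>w\cdot b$, we get $u\cdot a<u\cdot b$. The minimum is then attained only once, contradicting $u\in T$.

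Let $\Sigma$ be the finite set of sign vectors $(\operatorname{sign}\ell_\varphi(u))_\varphi$ of points $u\in T$. For $\sigma\in\Sigma$, choose $u^\sigma\in T$ with sign vector $\sigma$, and define the closed convex polyhedron
$$P_\sigma=\{u\in\mathbb R^n:\operatorname{sign}\ell_\varphi(u)\in\{0,\sigma_\varphi\}\text{ for all }\varphi\}.$$
Every weak inequality $\ell_\varphi\ge0$ or $\ell_\varphi\le0$ that holds at $u^\sigma$ holds throughout $P_\sigma$. Hence $P_\sigma\subseteq T$, and $\mu(u^\sigma)\subseteq\mu(u)$ for all $u\in P_\sigma$. The $P_\sigma$ cover $T$. Let $N$ be the nerve of this cover.

Intersecting the $P_\sigma$ with a sufficiently large cube centred at $0$ does not change the nerve. The resulting convex polytopes have a star-shaped union. By the nerve theorem, $N$ is contractible.

Choose $\lambda(\sigma)\in\mu(u^\sigma)$. If $u\in P_{\sigma_0}\cap\dots\cap P_{\sigma_e}$, then all $\lambda(\sigma_h)$ lie in $\mu(u)$. By (4), $\lambda$ is a simplicial map $N\to\Delta$.

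For $z\in Z_0$, set $s_\varphi(z)=+$ if $\varphi(z)=0$, set $s_\varphi(z)=-$ if $\varphi(z)=\infty$, and set $s_\varphi(z)=0$ otherwise. The set
$$U_\sigma=\{z\in Z_0:s_\varphi(z)\in\{0,\sigma_\varphi\}\text{ for all }\varphi\}$$
is open, since it is defined by conditions of the form $\varphi\neq0$ and $\varphi\ne\infty$.

Given $z\in Z_0$, choose a discrete valuation $\nu$ of $K(Z)$ whose ring dominates the Noetherian local domain $\mathcal O_{Z,z}$. It is trivial on $K$, and we rescale it so that $\nu(t)=1$. Put $u(z)=(\nu(x_i/x_1))_i$. Then $\nu(\varphi)=\ell_\varphi(u(z))$, so
$$s_\varphi(z)=\operatorname{sign}\ell_\varphi(u(z)).$$
Thus $z\in U_\sigma$ if and only if $u(z)\in P_\sigma$. Similarly, $z\in V_i$ if and only if $i\in\mu(u(z))$.

Finally, $g_l/x_1^{\deg g_l}=0$ in $K(Z)$. In a vanishing sum, the least valuation of a term is attained at least twice. Hence $u(z)\in T$. It follows that the $U_\sigma$ cover $Z_0$ and have both stated properties. ∎

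**Step 3: extending a class over $\mathcal X$.** Let $i>0$, and let $\alpha$ be a simplicial $i$-cocycle on $\Delta$ with values in $K$. Regard $\alpha$ as a cochain in $C(0)_0$ with constant components, taken to be zero on nonfaces. By Lemma 2.1(b), it is a cocycle modulo $C(-r)$ for every $r\ge1$.

By Lemma 2.1(c), the map $C(0)_0\to C(0)_0/C(-r)_0$ is a quasi-isomorphism for $r\gg0$. So there is a unique class
$$\xi\in H^{i+1}(C(0)_0)$$
that maps to $[\alpha]$ for all $r\geq1$. By the definition of $\Phi$, its image in $H^{i+1}(C_0)=H^i(X,\mathcal O_X)$ is $\Phi[\alpha]$.

Using (2), view $\xi$ as an element of $H^i(\mathcal X,\mathcal O_{\mathcal X})$. The Čech complex of $\mathcal R/t^r\mathcal R$ is $\bigoplus_k(C(k)/C(k-r))t^k$. Hence:

* the restriction of $\xi$ to $X\times\mathbb G_m$ is $\Phi[\alpha]\otimes1$;
* the restriction of $\xi$ to $\{t^r=0\}$ is represented by the constant cocycle $\alpha$ on the cover $\{D_+(y_h)\}$.

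**Step 4: vanishing.** Let $Z^{(r)}=\{t^r=0\}\subseteq Z$. Its underlying space is $Z_0$. The restriction of $\pi^*\xi$ to $Z^{(r)}$ is represented by $\alpha$ on the cover $\{V_h\}$.

On the refinement $\{U_\sigma\}$, it is represented by the constant cocycle $\lambda^*\alpha$. Since $N$ is contractible, $\lambda^*\alpha=\delta\beta$ for a $K$-valued cochain $\beta$ on $N$. By Lemma 3.1, $\beta$ defines a Čech cochain of $\mathcal O_{Z^{(r)}}$ with constant components, and its coboundary is our cocycle. So $\pi^*\xi$ vanishes on every $Z^{(r)}$.

By the theorem on formal functions, $\pi^*\xi$ vanishes in the $t$-adic completion of the finitely generated $K[t]$-module $H^i(Z,\mathcal O_Z)$. It is therefore a torsion element. Hence its image in
$$H^i(Z,\mathcal O_Z)\otimes_{K[t]}K(t)=H^i(Y,\mathcal O_Y)\otimes_KK(t)$$
is zero. This image is $f^*\Phi[\alpha]\otimes1$, so $f^*\Phi[\alpha]=0$.

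If $J$ is square-free, then $\Phi$ is surjective by Theorem A, so $f^*=0$. ∎

## 4. The Gröbner smoothing conjecture

A local ring $B$ of a variety is *pseudo-rational* if it is normal and Cohen–Macaulay, and the trace $f_*\omega_Y\to\omega_B$ is an isomorphism for every proper birational $f:Y\to\operatorname{Spec}B$ with $Y$ normal. This is the dual form of the definition of Lipman and Teissier [LT]. Regular local rings are pseudo-rational [LT, §4], and so are excellent $F$-rational local rings [Sm]. In characteristic zero the notion agrees with rational singularities.

We need the following standard consequence of duality; compare [Ko].

**Lemma 4.1.** *Let $f:Y\to V$ be a proper birational morphism of varieties. Suppose that $V$ is Cohen–Macaulay and that the trace $f_*\omega_Y\to\omega_V$ is an isomorphism. Then $H^i(V,\mathcal O_V)\to H^i(Y,\mathcal O_Y)$ is injective for all $i$.*

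*Proof.* Let $d=\dim V$. The lowest cohomology sheaf of the dualizing complex $\omega_Y^\bullet$ is $\omega_Y$, in degree $-d$. By hypothesis, the composite
$$f_*\omega_Y[d]\to Rf_*\omega_Y^\bullet\to\omega_V^\bullet=\omega_V[d]$$
is an isomorphism. So the second arrow has a right inverse. Apply $R\mathcal Hom(-,\omega_V^\bullet)$. By Grothendieck duality, $\mathcal O_V\to Rf_*\mathcal O_Y$ has a left inverse. ∎

### Proof of Theorem D

Let $d=\dim X$, and let $f:Y\to X$ be as in Theorem C. By Theorem A, the ring $H^0(\Delta;K)$ is isomorphic to the field $H^0(X,\mathcal O_X)$. So $\Delta$ is nonempty and connected.

*Part 2.* Let $V\subseteq X$ be the open set where $X$ is Cohen–Macaulay and $f_*\omega_Y\to\omega_X$ is an isomorphism. It contains all points of codimension less than $r$. By $(S_r)$, every point of $X\setminus V$ has depth at least $r$. Hence $H^i_{X\setminus V}(X,\mathcal O_X)=0$ for $i<r$.

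Together with Lemma 4.1, this shows that both maps
$$H^i(X,\mathcal O_X)\to H^i(V,\mathcal O_V)\to H^i(f^{-1}V,\mathcal O_Y)$$
are injective for $i<r$. Their composite factors through $f^*$, which is zero for $i>0$ by Theorem C. Thus $H^i(X,\mathcal O_X)=0$ for $0<i<r$.

By Theorem A and connectedness, $\widetilde H^i(\Delta;K)=0$ for all $i<r$. Equivalently,
$$H^{i+1}_{\mathfrak m}(R)_0=0\quad\text{for }i<r.\tag{5}$$

Now let $0\le i<\min\{r,d\}$. Every closed point of $X$ has depth greater than $i$. Serre duality on $\mathbb P^{n-1}$ and Serre vanishing give
$$H^{i+1}_{\mathfrak m}(R)_j=H^i(X,\mathcal O_X(j))=0\quad\text{for }j\ll0.$$
Each summand in (1) depends only on $\operatorname{supp}a$. A nonzero summand with $a\ne0$ would therefore give nonzero summands in arbitrarily negative degrees. So $H^{i+1}_{\mathfrak m}(R)$ is concentrated in degree zero, and it vanishes by (5). Also $H^0_{\mathfrak m}(R)=0$. Hence $\operatorname{depth}R\ge\min\{r,d\}+1$.

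*Part 1.* Apply part 2 with $r=d+2$. It shows that $R$ is Cohen–Macaulay and that $\Delta$ is acyclic over $K$. By (1), $H^{d+1}_{\mathfrak m}(R)_j=0$ for $j\ge0$, so $a(R)<0$. Theorem A transfers both properties to $K[\Delta]$.

*Part 3.* We have $R_{x_i}=(R_{x_i})_0[x_i^{\pm1}]$. For rings of finite type over a field, $F$-rationality localizes, descends along faithfully flat maps, and ascends along smooth maps (see [V] for the last). So $X$ is $F$-rational if and only if $\operatorname{Spec}R\setminus\{\mathfrak m\}$ is. This proves one implication.

For the converse we use the Fedder–Watanabe criterion [FW], in the form stated in [CDV, proof of Corollary 3.4(iii)]. It says that a positively graded domain over $K$ is $F$-rational if it is Cohen–Macaulay, $F$-injective, $F$-rational on the punctured spectrum, and has negative $a$-invariant.

If $X$ is $F$-rational, then by part 1 only $F$-injectivity remains to be checked. This is [KV, Corollary 4.11]. It also follows from Theorem A: Frobenius maps the summand of (1) indexed by $a$ to the summand indexed by $pa$, by the injective map $\mathrm{id}\otimes\mathrm{Frob}$ on $\widetilde H^*(\operatorname{lk}_\Delta(\operatorname{supp}a);\mathbb F_p)\otimes K$.

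*Part 4.* Let $X$ be normal, and use the notation of §3. The scheme $\mathcal X$ is normal away from the reduced Cartier divisor $X_0$. Its local rings at the generic points of $X_0$ are discrete valuation rings, and it has depth at least two at the other points of $X_0$. So $\mathcal X$ is normal.

By Zariski's main theorem, the proper surjection $\pi:Z_0\to X_0$ has connected fibres. For a vertex $i$ of $\Delta$, the open set $D_+(x_i)\subseteq X_0$ is a union of affine spaces through a common point. It is connected, and hence so is its preimage $V_i$. Moreover, $V_i\cap V_j\neq\emptyset$ for every edge $\{i,j\}$.

Let $\Pi=\pi_1(\Delta)$, and let $(c_{ij})$ be a $\Pi$-valued $1$-cocycle defining the universal cover of $\Delta$. On the cover $\{V_i\}$ it defines a Zariski $\Pi$-torsor over $Z_0$. This torsor is trivial, because the refined cocycle $\lambda^*c$ is a coboundary on the contractible complex $N$.

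So there are locally constant functions $b_i:V_i\to\Pi$ with $c_{ij}=b_ib_j^{-1}$ on $V_i\cap V_j$. Each $b_i$ is constant because $V_i$ is connected. Hence $c$ is a coboundary on $\Delta$. The universal cover is therefore trivial, and $\Pi=1$.

If $X$ is a pseudo-rational surface, then $\Delta$ is a simply connected $2$-complex with $H^2(\Delta;K)=0$. The free abelian group $H_2(\Delta;\mathbb Z)$ must then vanish. By the Hurewicz and Whitehead theorems, $\Delta$ is contractible. ∎

### Proof of Corollary E

By Lemma 4.1, $f^*$ is injective. By Theorem C, the map $\Phi:H^i(\Delta;K)\to H^i(X,\mathcal O_X)$ is therefore zero for every $i>0$. Part 3 of Theorem A, with indices $(i+1,0)$, now reads
$$h^i(X,\mathcal O_X)+\dim H^{i+1}(\Delta;K)\le h^i(X_0,\mathcal O_{X_0})-\dim H^i(\Delta;K).\qquad∎$$

## References

[BBE] P. Berthelot, S. Bloch, H. Esnault, *On Witt vector cohomology for singular varieties*, Compos. Math. 143 (2007), 363–392.

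[Be] V. Berkovich, *Smooth $p$-adic analytic spaces are locally contractible*, Invent. Math. 137 (1999), 1–84.

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, Cambridge University Press, 1993.

[C] Y. Cid-Ruiz, *Fiber-full modules and a local freeness criterion for local cohomology modules*, arXiv:2106.07777.

[CDV] A. Constantinescu, E. De Negri, M. Varbaro, *Singularities and radical initial ideals*, Bull. London Math. Soc. 52 (2020); arXiv:1906.03192.

[CS] Y. Cid-Ruiz, I. Smirnov, *Effective generic freeness and applications to local cohomology*, arXiv:2302.08196.

[CV] A. Conca, M. Varbaro, *Square-free Gröbner degenerations*, Invent. Math. 221 (2020), 713–730; arXiv:1805.11923.

[E] D. Eisenbud, *Commutative algebra with a view toward algebraic geometry*, Springer, 1995.

[FW] R. Fedder, K.-i. Watanabe, *A characterization of $F$-regularity in terms of $F$-purity*, in Commutative Algebra, MSRI Publ. 15 (1989), 227–245.

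[HTVW] H. Huang, Y. Tarasova, M. Varbaro, E. Witt, *Smooth Herzog projective curves*, arXiv:2512.00584.

[Kn] A. Knutson, *Frobenius splitting, point-counting, and degeneration*, arXiv:0911.4941.

[Ko] S. Kovács, *A characterization of rational singularities*, Duke Math. J. 102 (2000), 187–191.

[KV] M. Koley, M. Varbaro, *Gröbner deformation and $F$-singularities*, arXiv:2107.12116.

[LT] J. Lipman, B. Teissier, *Pseudo-rational local rings and a theorem of Briançon–Skoda about integral closures of ideals*, Michigan Math. J. 28 (1981), 97–116.

[R] R. Ramkumar, *Hodge theory and Gröbner degenerations*, arXiv:2610.34641.

[Sm] K. E. Smith, *$F$-rational rings have rational singularities*, Amer. J. Math. 119 (1997), 159–180.

[Te] J. Tevelev, *Compactifications of subvarieties of tori*, Amer. J. Math. 129 (2007), 1087–1104.

[Th] A. Thuillier, *Géométrie toroïdale et géométrie analytique non archimédienne*, Manuscripta Math. 123 (2007), 381–451.

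[V] J. D. Vélez, *Openness of the $F$-rational locus and smooth base change*, J. Algebra 172 (1995), 425–453.

[Y] H. Yu, *$N$-fiber-full modules*, arXiv:2103.02918.
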